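\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cond}{\operatorname{cond}}

\theoremstyle{plain}
\newtheorem{claim}{Claim}[subsection]
\newtheorem{theorem}[claim]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[claim]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{note}{Note}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Stable Model of $X_0(p^n)$, and the Components of Modular Curves at $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
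\maketitle

\begin{abstract}
We present the Lubin--Tate curve of infinite level as an abelian cover of a disk with two branch points, and use this to compute stable reductions of modular curves.
At $p=2$, every supersingular component of positive genus, at any level, is one of $y^2+y=x^3$, $y^2+y=x^5$ and $y^2+y=x^5+x^3$.
All three occur, so Weinstein's classification for odd $p$ does not extend unchanged to $p=2$.
For every odd $p$ and every $n$ we determine the stable model of $X_0(Np^n)$, including the dual graph and the width of every node.
\end{abstract}

\section{Introduction}

This paper determines the stable model of $X_0(p^n)$ for all odd $p$, and finds the supersingular components of all modular curves at $p=2$.
Models are always over the ring of integers of $\C_p$, and the \emph{width} of a node $xy=c$ is $v_p(c)$.
The cases $n=1$ and $n=2$ are due to Deligne--Rapoport \cite{DR} and Edixhoven \cite{E}.
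McMurdy \cite{M1} computed the stable model of $X_0(125)$, gave evidence relating its components to CM points, and conjectured the answer for $X_0(p^3)$.
That model was found by Coleman and McMurdy for $p\geq5$ \cite{MC,CM}.
Later McMurdy treated $X_0(81)$ \cite{M2}, and Tsushima treated $X_0(p^4)$ for $p\geq 13$ \cite{Ts1} as well as certain affinoids of $X_0(p^n)$ \cite{Ts2}.

At arbitrary level the main result is Weinstein's \cite{W}.
For odd $p$ he showed that each supersingular component is dominated by $y^p-y=x^{p+1}$ or $y^p-y=x^2$, and he described a tree whose quotients are the dual graphs.
He notes that his method does not give the widths.
Helminck \cite{H} then computed, for $p\geq5$, the metric graph which remains when all hanging trees are removed.
Those trees carry most of the supersingular genus, and their absence for $n\geq5$ is the obstacle met in \cite{BCD}.
For $p=2$, Imai and Tsushima handled level $\Gamma_1(8)$ and the representations of conductor exponent three \cite{IT1,IT2}, where the curve $y^2+y=x^3$ appears.

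In Section \ref{Sec:Cover} we write the Lubin--Tate curve as $\mathrm N(A)-\mathrm N(V)=t$, where $\mathrm N$ is a norm map attached to a quadratic extension of $\Q_p$.
Like a Fermat curve, it is then an abelian cover, and its components can be located one character at a time.
The theorem of Tunnell and Saito shows that few characters need to be examined.
Section \ref{Sec:Two} examines them for $p=2$ and arrives at our first main result, Theorem \ref{Thm:Two}, which gives the three curves of the abstract.
Two of them have genus $2$, whereas putting $p=2$ in Weinstein's list gives only genus $0$ and $1$.
Section \ref{Sec:Odd} contains the second main result, Theorem \ref{Thm:Odd}, which together with Claim \ref{Claim:Three} describes $X_0(Np^n)$ for all odd $p$.

Several ideas come from \cite{W}: working at infinite level, organizing the components around CM points, and using non-abelian Lubin--Tate theory to see that none is missed.
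For odd $p$, the curves and stabilizers that we find at infinite level are his.
Our use of Swan conductors follows Obus--Wewers \cite{OW} and Dang \cite{Da}.
For $p=2$ we do not determine the branching of the trees or the widths.

\section{The Lubin--Tate Curve as an Abelian Cover}\label{Sec:Cover}

In this section $p$ is any prime.
After listing the results that we assume, we construct the abelian cover and compute its ramification.
We then reduce the search for components to a short list of characters.

\subsection{Results Assumed}

Let $D$ be the quaternion division algebra over $\Q_p$ and $D^1$ its norm one group.
Put $\Gamma=SL_2(\Q_p)$ and $G=GL_2(\Q_p)\times D^\times$.
The group $G$ acts on the height two Lubin--Tate space $\M$ of infinite level over $\C_p$.
We write $\X$ for a connected component of $\M$.
Its stabilizer consists of the $(g,d)$ with $\det g=\mathrm{Nrd}\,d$.
For $H\subset\Gamma$ compact open, $\X_H=\X/H$ is a smooth rigid curve.
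By Serre--Tate theory, the supersingular locus of $X(Np^n)$, with $N\geq3$ prime to $p$, is a disjoint union of such curves.

Points will be Berkovich points.
The residue field of $\xi\in\M$ is the union of those of its images at finite level, and it is unchanged by tilting.
We say that $\xi$ has \emph{reduction} $C$ if this field is the perfection of $\bar\F_p(C)$.
Let $H^1(\xi)$ be the direct limit of the groups $H^1(-,\bar\Q_\ell)$, $\ell\neq p$, of the residue curves of the images of $\xi$.
Call $\xi$ \emph{essential} if $H^1(\xi)\neq0$.

Let $\HH$ be the direct limit, over all finite levels of $\M/p^{\Z}$, of the direct sum of $H^1$ of all residue curves.
An element of $\HH$ has a value in each $H^1(\xi)$, and is determined by these values.
The elements supported on a $G$-stable set $S$ form a direct summand $\HH_S$.
For a supercuspidal representation $\pi$ of $GL_2(\Q_p)$, let $\pi'$ be its Jacquet--Langlands transfer and $\cond\pi$ its conductor exponent.

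\medskip\noindent
(A) \cite[\S\S6--7]{SW}, \cite[\S2]{W}.
The tilt of $\X$ is the space of maps $f:\OO^2\to\OO(1/2)$ on the Fargues--Fontaine curve whose determinant is a fixed nonzero section $t$ of $\OO(1)$, vanishing at the point $\infty$ given by $\C_p$.
The image and kernel of $f$ at $\infty$ define equivariant period maps
$$\pi_{GH}:\X\to\PP^1,\qquad \pi_{HT}:\X\to\Omega=\PP^1\setminus\PP^1(\Q_p).$$
They are pro-\'etale torsors under $\Gamma$ and $D^1$ respectively.

\medskip\noindent
(B) \cite{Ca,Dt}.
The group $H^1_c(\M/p^\Z)$ consists of twists of the Steinberg representation, in weight $0$, and a supercuspidal part, in weight $1$.
Since loops in a dual graph would have weight $2$, every $\X_H$ is a tree.
The weight $1$ part is
$$\HH\cong\bigoplus_\pi\ (\pi\boxtimes\pi'^\vee)^{\oplus2},$$
where $\pi$ runs over supercuspidals whose central character is trivial on $p$.

\medskip\noindent
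(C) \cite{Tu2,Sa}.
Let $E/\Q_p$ be quadratic, with character $\omega_E$.
A character of $E^\times$ extending the central character of $\pi$ occurs in exactly one of $\pi$ and $\pi'$, with multiplicity one.
If the central character is trivial, the trivial character occurs in $\pi$ exactly when $\epsilon(\pi)\epsilon(\pi\otimes\omega_E)=\omega_E(-1)$.

\medskip\noindent
(D) \cite{Tu1,BH}.
The unramified quadratic twist multiplies $\epsilon(\pi)$ by $(-1)^{\cond\pi}$.
We have $\cond(\pi\otimes\lambda)\leq\max(\cond\pi,2\cond\lambda)$, with equality when the two terms differ.
If the least conductor of a twist of $\pi$ is $2k+2$ or $2k+3$, then $\dim\pi'$ is $2p^k$ or $(p+1)p^k$ respectively.

\subsection{An Equation of Fermat Type}

Fix a quadratic extension $E=\Q_p(\alpha)$, with normalized valuation $v_E$, unit filtration $U_E^j$ and norm one group $E^1$.
Identify $\Q_p^2$ with $E$, and identify $\OO(1/2)$ with the pushforward of the line bundle $L=\OO(1)$ on the Fargues--Fontaine curve of $E$.
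This embeds $E^\times\times E^\times$ in $G$.
Any $f$ as in (A) can be written uniquely as
$$f(e)=eA+\bar eV\qquad(e\in E),$$
with $A$ and $V$ sections of $L$.
The pair $(e_1,e_2)$ multiplies $A$ by $e_2/e_1$ and $V$ by $e_2/\bar e_1$.
By Hilbert's Theorem 90, the pairs which stabilize $\X$ act through the whole of $E^1\times E^1$.

The sections of $L$ and of $\OO(1)$ form perfectoid open disks $\DD_E$ and $\DD$ over $\bar\F_p$, the universal covers of the Lubin--Tate groups of $E$ and $\Q_p$.
With the origins removed, these are the tilts of the completions of $E^{ab}$ and $\Q_p^{ab}$.
Units act by local reciprocity, and the zero of a section is the corresponding untilt, taken modulo Frobenius \cite[\S II.2.1]{FS}.

\begin{claim}\label{Claim:Fermat}
There is a map $\mathrm N:\DD_E\to\DD$ with $\mathrm N(es)=e\bar e\,\mathrm N(s)$ such that the tilt of $\X$ is given by
$$\mathrm N(A)-\mathrm N(V)=t.$$
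Away from the origin, $\mathrm N$ is the Galois cover with group $E^1$ defined by $\Q_p^{ab}\subset E^{ab}$.
\end{claim}
\begin{proof}
Fix an isomorphism $\det\OO(1/2)\cong\OO(1)$ and put $\mathrm N(s)=s\wedge\alpha s$.
The identity $es\wedge s'=s\wedge\bar es'$ gives $\mathrm N(es)=e\bar e\,\mathrm N(s)$, and also
$$f(1)\wedge f(\alpha)=(A+V)\wedge(\alpha A+\bar\alpha V)=\mathrm N(A)-\mathrm N(V).$$
The zero of $\mathrm N(s)$ is the image of the zero of $s$.
Hence, up to a power of Frobenius, $\mathrm N$ comes from a continuous embedding of the completion of $\Q_p^{ab}$ in that of $E^{ab}$ which is the identity on $\Q_p^{unr}$.
Rescaling our isomorphism by an element of $\Q_p^\times$ makes this the inclusion.
Its Galois group is $E^1$ by class field theory.
\end{proof}

Give $\DD$ the usual coordinate of the formal multiplicative group, and let $a$, $b$, $t$ be the coordinates of $\mathrm N(A)$, $\mathrm N(V)$, $t$.
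Thus
$$1+a=(1+b)(1+t).$$
Normalize the valuation $v$ of $\C_p^\flat$ by $v(t)=1$.
Up to perfection, the tilt of $\X$ is an $E^1\times E^1$-cover of the open $b$-disk in characteristic $p$, branched at $a=0$ and $b=0$.
A \emph{pair} $\chi=(\chi_1,\chi_2)$ of characters of $E^1$ defines the character $\chi_1(a)\chi_2(b)$ of its Galois group.

\begin{definition}
The \emph{level} of a character $\theta\neq1$ of $E^1$ is the largest $j$ such that $\theta$ is nontrivial on $E^1\cap U_E^j$.
We call $\theta$ \emph{minimal} if its level is as small as possible.
Let $c(\theta)-1$ be the Swan conductor of $\theta$ as a Galois character of $\bar\F_p((b))$.
\end{definition}

If $E$ is ramified with uniformizer $\varpi$, put $d=v_E(\varpi-\bar\varpi)-1$.
So $d=0$ for odd $p$, and $d\in\{1,2\}$ for $p=2$.

\begin{claim}\label{Claim:Levels}
If $E$ is unramified, every level $j\geq0$ occurs, and has $c=p^j$.
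If $E$ is ramified, the levels are $d$, with $c=p^d$, and $d+2k+1$ for $k\geq0$, with $c=p^{d+k}(p+1)/2$.
In the ramified case the only minimal character is $\eta(e/\bar e)=(-1)^{v_E(e)}$.
\end{claim}
\begin{proof}
In the unramified case the norm is surjective on each graded piece of the units.
In the ramified case, $v_E(e/\bar e-1)$ equals $d$ when $v_E(e)$ is odd, and equals $d+1+2v_p(y)$ when $e=1+y\varpi$ with $y\in\Z_p$.
This gives the levels, and shows that each graded piece of $E^1$ of positive level has order $p$.
By the theory of the field of norms \cite[3.3.6]{Wi}, a character of level $j$ has Swan conductor $\psi(\varphi_{E/\Q_p}(j))$.
Here $\psi$ is the Herbrand function of the cyclotomic tower, which interpolates the values $\psi(k)=p^k-1$ linearly.
In the ramified case $\varphi_{E/\Q_p}(j)=(j+d)/2$ for $j\geq d$.
\end{proof}

\subsection{Ramification of the Cover}

A type 2 point $\zeta$ of the $b$-disk corresponds to a closed disk, and we let $\rho=\rho(\zeta)$ be the valuation of its radius.
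Write $\zeta_\beta$ for the disk $v(b)\geq\beta$.
Let $R(\zeta)$ be the group of pairs which are unramified at $\zeta$, modulo those which are split there.
Any point of $\X$ over $\zeta$ has as its reduction the abelian cover of the residue line with character group $R(\zeta)$.
A pair \emph{contributes} at $\zeta$ if it is unramified there and occurs in $H^1$ of this cover.

Kato attaches to a character $\chi$ a depth $\delta(\zeta)\geq0$, which vanishes exactly when $\chi$ is unramified at $\zeta$.
When $\delta>0$ he also attaches a nonzero differential $\omega$ on the residue line.
We use the following properties (\cite{K1,K2}; see \cite[\S5.3]{OW}, and \cite[\S3]{Da} for equal characteristic).
\begin{itemize}
\item If two characters have different depths, their product has the depth and differential of the deeper one. If the depths are equal, the differentials add unless their sum is zero, in which case the depth drops.
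\item The depth is continuous and piecewise linear. Its slope in the direction of a point $P$ of the residue line is $-1-\mathrm{ord}_P\,\omega$ if $\delta>0$. If $\delta=0$, the slope is the Swan conductor at $P$ of the residual character.
\item If the residue disk at $P$ has no branch point, then $\omega$ is regular at $P$ (or, if $\delta=0$, the residual character is unramified at $P$).
\end{itemize}

Suppose that the disk $\zeta$ contains no branch point, and let $s(\zeta)$ be the outward slope of $\delta$.
Since $\omega$ has degree $-2$, \emph{$s$ cannot increase as the disk shrinks}.
If $\delta(\zeta)=0$, the residual character is ramified only at infinity, with Swan conductor $s$, and $\chi$ is split on all smaller disks.
If it is nontrivial, its eigenspace in $H^1$ has dimension $s-1$.
So $\chi$ contributes exactly when $\delta=0$ and $s\geq2$.

\begin{claim}\label{Claim:Single}
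Let $c=c(\theta)>1$.
Then $\theta(b)$ has depth $\max(0,c\,v(b)-\rho)$ at $\zeta$.
It has residual Swan conductor $1$ when $\rho=c\,v(b)$, and is split when $\rho>c\,v(b)$.
The same holds for $\theta(a)$, with $a$ in place of $b$.
\end{claim}
\begin{proof}
A reduced Witt vector over $\bar\F_p((b))$ for the $p$-part of $\theta$ shows that, at $\zeta_\beta$, the depth is $(c-1)\beta$ and $\omega$ is a multiple of $b^{-c}db$.
So $s=1$ on entering any nonzero residue class, and it stays $1$ until the depth vanishes.
The tame part of $\theta$ is split on these classes.
\end{proof}

\begin{claim}\label{Claim:Axis}
Let $\beta\geq1$.
A nontrivial pair is unramified at $\zeta_\beta$ if and only if $\chi_2$ is tame and $c(\chi_1)\leq\beta$.
It is split if and only if $\chi_2=1$ and $c(\chi_1)<\beta$.
The reduction over $\zeta_\beta$ is rational except in the following cases.
$$\begin{array}{lll}
E\text{ unramified},&\beta=1:& y^{p+1}-x^{p+1}=1,\\
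E\text{ unramified},&\beta=p^j,\ j\geq1:& y^p-y=x^{p+1},\\
E\text{ ramified},\ p\text{ odd},&\beta=p^k(p+1)/2:& y^p-y=x^2.
\end{array}$$
A pair with $\chi_2$ tame contributes only at these points.
\end{claim}
\begin{proof}
If $\chi_2$ is wild, its differential has a pole at $b=0$ which that of $\chi_1(a)$ cannot cancel.
With Claim \ref{Claim:Single} this gives the unramified pairs.
The tame $\chi_2$ extract a root of $b$, of order $p+1$ for unramified $E$ and of order $2$ for tamely ramified $E$.
For $\beta=1$ the tame $\chi_1$ extract the same root of $a$.
For $\beta>1$ the $\chi_1$ with $c(\chi_1)=\beta$ give one Artin--Schreier cover of conductor $1$.
This gives the split pairs and the equations.

Now let $\chi_2$ be tame and let $\zeta$ be any other point at which the pair is unramified.
If the disk $\zeta$ has no branch point, then $s\leq1$.
Otherwise it contains $a=0$, so $\chi_1$ is tame, and the residual character is tame with at most two branch points.
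In neither case does the pair contribute.
\end{proof}

\subsection{Reduction to Minimal Characters}

Suppose that a character $\mu$ of $E^\times$ occurs in $\pi$, and $\mu'$ occurs in $\pi'$.
Then $\pi\boxtimes\pi'^\vee$ contains the pair
$$\chi_1(e/\bar e)=\mu(\bar e)/\mu'(e),\qquad \chi_2(e/\bar e)=\mu(e)/\mu'(e),$$
and every pair that it contains arises in this way.

\begin{claim}\label{Claim:Select}
(1) For every supercuspidal $\pi$ there is an $E$ such that $\pi\boxtimes\pi'^\vee$ contains a pair with $\chi_2$ minimal.

(2) Let $p=2$.
If $(\eta,\eta)$ occurs for some ramified $E$, then a twist of $\pi$ has trivial central character and conductor $3$ or $5$.
Conversely, for such $\pi$ the pair $(\eta,\eta)$ occurs for $E=\Q_2(\sqrt2)$.
\end{claim}
\begin{proof}
By (C), for (1) it is enough to find an $E$ for which the set of characters in $\pi'$ is not stable under multiplication by the minimal characters, viewed on $E^\times/\Q_p^\times$.
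If $\dim\pi'=2p^k$, the unramified $E$ will do, because its tame characters form a group of order $p+1$, which does not divide $2p^k$.
Otherwise a twist of $\pi$ has odd conductor, so by (D) $\pi'$ differs from its unramified quadratic twist.
Its trace is then nonzero on some element of $D^\times$ of odd valuation, and the ramified field generated by that element will do.

For (2), the pair is $(\eta,\eta)$ exactly when $\mu$ factors through the norm and $\mu'=(-1)^{v_E}\mu$.
After twisting $\pi$ we may take $\mu=1$.
By (C), the trivial character then occurs in $\pi$ but not in its unramified quadratic twist.
So $\cond\pi+\cond(\pi\otimes\omega_E)$ is odd.
Since $\cond\omega_E\leq3$, (D) shows that both conductors are at most $6$, and one of them is $3$ or $5$.
Conversely, if $\cond\pi$ is $3$ or $5$ and $E=\Q_2(\sqrt2)$, then $\cond(\pi\otimes\omega_E)=6$ and the argument reverses.
\end{proof}

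\begin{claim}\label{Claim:Exhaust}
Every essential point of $\M$ is $G$-conjugate to a point at which, for some $E$, a pair with $\chi_2$ minimal contributes.
If $p=2$ and the pair is $(\eta,\eta)$, we may take $E=\Q_2(\sqrt2)$.
\end{claim}
\begin{proof}
Let $S$ be the orbit of the point.
By (B), $\HH_S$ contains some $\pi\boxtimes\pi'^\vee$, and hence an eigenvector for a pair $\chi$ as in Claim \ref{Claim:Select}.
This vector has a nonzero value at some $\xi\in S$.
The decomposition group of $\xi$ in $E^1\times E^1$ acts on that value through $\chi$, so $\chi$ contributes there.
\end{proof}

\begin{note}
For odd $p$ all minimal characters are tame, so Claims \ref{Claim:Axis} and \ref{Claim:Exhaust} recover Weinstein's list.
For $p=2$ it remains to study the pairs $(\chi_1,\eta)$.
\end{note}

\section{Components at the Prime $2$}\label{Sec:Two}

In this section $p=2$ and $E$ is ramified.
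We treat first the pairs $(\chi_1,\eta)$ with $\chi_1\neq\eta$, and then $(\eta,\eta)$.
Each case produces one curve of genus $2$.

We use three elementary observations.
First, a quadratic character of $E^1$ cuts out an extension of $\Q_2^{ab}$ which is Galois over $\Q_2$.
Its Artin--Schreier class is therefore Frobenius invariant, and is given by an odd polynomial in $1/b$ with coefficients in $\F_2$.
Second, if $d=2$ then $E^1=\{\pm1\}\times(E^1\cap U_E^3)$, and squaring raises levels in the second factor by $2$.
So characters of level $3$ are quadratic, and squaring a character of higher level lowers its level by $2$.
Third, in the equation $y^2+y=\sum c_ix^i$ on the unit disk we may discard constants and terms of positive valuation, and replace $cx^{2i}$ by $\sqrt c\,x^i$.
Once only odd powers remain, the cover is unramified exactly when the coefficients are integral.

\subsection{Pairs of Unequal Level}

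\begin{claim}\label{Claim:Unequal}
Suppose that $\chi=(\chi_1,\eta)$ contributes at $\zeta$, where $\chi_1\neq\eta$.
Then the reduction over $\zeta$ is $y^2+y=x^3$, unless $d=1$ and $\chi_1$ has level $2$.
That case occurs, and its reduction is $y^2+y=x^5+x^3$, on which $-1\in\Gamma$ acts as the hyperelliptic involution.
\end{claim}
\begin{proof}
The depths of $\chi_1(a)$ and $\eta(b)$ at $\zeta$ are equal.
They are positive, since otherwise $s\leq1$ by Claim \ref{Claim:Single}.
So $\chi_1$ has level $d+2k+1$ for some $k\geq0$, and $c(\chi_1)v(a)=2^dv(b)$.
This forces $v(a)=1$ and $v(b)=\beta$, where $\beta=3\cdot2^{k-1}$.

Let $(\theta_1,\theta_2)$ be unramified at $\zeta$, with $\theta_2\neq1$.
Then $\theta_2$ has positive depth, so $c(\theta_1)=\beta c(\theta_2)$.
Comparing powers of $3$ gives $\theta_2=\eta$.
Hence $R(\zeta)$ is generated by $\chi$ and the pairs $(\theta,1)$ with $c(\theta)=\rho$.
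If $\rho$ is not a value of $c$, then $R(\zeta)$ has order $2$ and $s(\zeta)$ is odd.

At $\zeta_\beta$ the depth of $\chi$ is $(2^d-1)\beta$, and its differential is a multiple of $(\kappa+b^{-2^d})\,db$ with $\kappa\neq0$.
This has a single zero, of order $2^d$.
Since $s(\zeta)\geq2$, the point $\zeta$ lies in that direction.
Along the path from $\zeta_\beta$ to $\zeta$ we therefore have
\begin{equation}\label{Eq:Integral}
(2^d-1)\beta=\int_\beta^\rho s,
\end{equation}
where $s$ is a non-increasing step function which begins at $2^d+1$ and ends at $s(\zeta)\geq2$.
There are four cases.

\emph{Case $d=1$, $k\geq1$.}
Equation \eqref{Eq:Integral} gives $4\beta/3\leq\rho<3\beta/2$.
This range contains no value of $c$.
So $s(\zeta)=3$ and the reduction is $y^2+y=x^3$.

\emph{Case $d=2$, $k\geq1$.}
The pair $\chi^2=(\chi_1^2,1)$ is unramified and $c(\chi_1^2)=2\beta$, so $\rho\geq2\beta$.
Equation \eqref{Eq:Integral} then forces $s(\zeta)=2$.
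As this is even, $\chi^2$ is not split, and $\rho=2\beta$.
Thus $R(\zeta)$ is cyclic of order $4$, and its nontrivial elements have Swan conductors $2,1,2$.
The reduction has genus $1$, and it has $2$-rank zero by the Deuring--Shafarevich formula.
So it is $y^2+y=x^3$.

\emph{Case $d=2$, $k=0$.}
Here $\rho<15/4$, so $R(\zeta)$ has order $2$ and $s(\zeta)$ is $3$ or $5$.
The value $5$ would give $\rho=12/5$.
The class of $\chi$ is
$$(a^{-5}+\varepsilon_1a^{-3}+\varepsilon_2a^{-1})+(b^{-3}+\varepsilon b^{-1}).$$
Expand this in powers of $b-b_1$, where $v(b_1)=3/2$.
Since $\binom{-5}{3}$ is odd and $\binom{-3}{3}$ is even, the cubic coefficient has valuation $-8$.
For $j\geq1$, the $2^j$-th root of the coefficient in degree $3\cdot2^j$ has valuation at least $-27/4$.
So $\chi$ can be unramified only if $3\rho\geq8$, which excludes $\rho=12/5$.
The reduction is again $y^2+y=x^3$.

\emph{Case $d=1$, $k=0$.}
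Here $2\leq\rho<9/4$, and $\rho=2$ exactly when $s(\zeta)=3$.
If $\rho>2$ then $s(\zeta)$ would be odd, so in fact $\rho=2$.
Since $\chi_1$ has Swan conductor $2$, it has order $4$ and square $\eta$.
So $\chi$ is given by a Witt vector $(1/a,\ \lambda/a+1/b)$ with $\lambda\in\bar\F_2$.

Put $b=b_1+t^2x$ with $v(b_1)=3/2$, and write $1/a=1/a_1+g$, where $a_1$ is the value of $a$ at $x=0$.
Then $g$ reduces to $x$.
Subtracting a constant Witt vector leaves $(g,\ g/a_1+\lambda g+1/b)$.
Apart from a constant and terms of positive valuation, the second entry is $c_1x+c_2x^2+c_3x^3$, where
$$c_1=\frac{(1+t)t^2}{a_1^3}+\frac{t^2}{b_1^2}+\lambda,\qquad c_2=1+\frac{t^4}{b_1^3},\qquad c_3=\frac{t^6}{b_1^4}.$$
So $\chi$ is unramified exactly when $c_1^2+c_2$ is integral.
On the circle $v(b_1)=3/2$, the function $t^2(c_1^2+c_2)$ has the same reduction as $1+c_3$.
Hence suitable $b_1$ exist, and for all of them $c_3$ reduces to $1$.
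The reduction is
$$y_0^2+y_0=x,\qquad y_1^2+y_1=xy_0+x^3+\lambda'x.$$
Eliminating $x$ gives the class of $y_0^5+y_0^3+\lambda''y_0$, and a translation of $y_0$ removes the last term.

Finally, no nontrivial pair is split at this $\zeta$, so $E^1\times E^1$ fixes the point above it.
The element $-1\in\Gamma$ acts as $(-1,-1)$.
Since $v_E(2)=2$, we have $\chi_1(-1)=-1$ and $\eta(-1)=1$.
So it acts on $H^1$ by $-1$.
\end{proof}

\subsection{The Pair $(\eta,\eta)$}

\begin{claim}\label{Claim:Equal}
Let $E=\Q_2(\sqrt2)$.
The pair $(\eta,\eta)$ contributes at exactly two points, $\zeta'$ and $\zeta''$.
At each of them it is the only nontrivial unramified pair.
The reductions are $y^2+y=x^3$ and $y^2+y=x^5$ respectively.
\end{claim}
\begin{proof}
Put $u=1/b$ and $w=t(u+1)$, so that $1/a=u/(1+w)$.
The class of $\eta(b)$ is $u^3+\varepsilon u$.
Where $v(w)>0$, the class of $(\eta,\eta)$ is therefore
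$$F=u^3(w+w^4+w^5+w^8+\cdots)+\varepsilon u(w+w^2+\cdots).$$
As a rational function $F$ has two triple poles, so $y^2+y=F$ has genus $3$.
It is thus enough to find one point of genus $1$ and one of genus $2$.

On the disk $v(u)\geq-3/8$, the function $F$ equals $tu^4+tu^3$ up to terms of positive valuation.
Let $u_1$ be a root of $t^3u^8+tu^2+1$, so that $v(u_1)=-3/8$.
Putting $u=u_1+t^{-1/3}x$ turns the class of $F$ into that of $x^3$.
This disk is $\zeta'$.

On the disk $v(u)\geq-3/4$ we have
$$F=tu^4+tu^3+t^4u^7+t^5u^8+\varepsilon tu^2+F_1,\qquad v(F_1)\geq-1/4.$$
Put $u=u_2+t^{-1/2}x$ with $v(u_2)=-3/4$, and let $z=1+t^3u_2^4$.
Apart from a constant, integral multiples of $x$ and $x^2$, and terms of positive valuation, $F$ becomes
$$t^{1/2}u_2^2z\,x+u_2z\,x^2+t^{-1/2}z\,x^3+(t^{-1}+t^2u_2^3)\,x^4+t^{3/2}u_2^2\,x^5.$$
The terms in $x$, $x^2$ and $x^4$ have trivial total class when
$$t^3u_2^8z^4+tu_2^2z^2+1+t^3u_2^3=0.$$
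On the disk $v(z)\geq3/4$ the left side has the same nonconstant reduction as $t^3u_2^8z^4+1$.
So there is a solution, with $v(z)=3/4$.
For this $u_2$ the coefficient of $x^3$ has positive valuation and that of $x^5$ reduces to $1$.
A translation removes the linear term and leaves $y^2+y=x^5$.
This disk is $\zeta''$.

At both points $v(a)=v(b)$, and every nontrivial character of $E^1$ has positive depth.
So the two entries of a nontrivial unramified pair have the same level.
If this level exceeded $2$, some power of the pair would have both levels equal to $3$.
Its entries would then be equal or differ by $\eta$, and its class would have the form
\begin{multline*}
F_2=u^5(w+w^2+w^3+w^8+\cdots)+\varepsilon_1u^3(w+w^4+\cdots)\\
+\varepsilon_2u(w+w^2+\cdots)+\varepsilon_3(u^3+\varepsilon u).
\end{multline*}
The first summand has derivative $u^4(t+w^2+tw^2+O(w^8))$ with respect to $u$.
It follows that
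$$v(F_2)=-\tfrac54,\ \ v(dF_2/dx)\leq-\tfrac56\ \text{ at }\zeta',\qquad
v(F_2)=-\tfrac72,\ \ v(dF_2/dx)=-3\ \text{ at }\zeta''.$$
But an unramified class is $g^2+g$ plus an integral function, which would give $v(dF_2/dx)\geq v(g)=v(F_2)/2$.
This fails at both points.
\end{proof}

\subsection{The List of Components}

\begin{theorem}\label{Thm:Two}
Let $C$ be the normalization of a component of a semi-stable reduction at $2$ of a modular curve of any level.
If $C$ lies in the supersingular locus and has positive genus, then it is one of
$$y^2+y=x^3,\qquad y^2+y=x^5,\qquad y^2+y=x^5+x^3.$$
All three occur in $X(N2^n)$ for odd $N\geq3$ and large $n$.
\end{theorem}
\begin{proof}
By Claims \ref{Claim:Exhaust}, \ref{Claim:Axis}, \ref{Claim:Unequal} and \ref{Claim:Equal}, these are exactly the reductions of the essential points of $\M$.
So $C$ is dominated by one of them.
If $C$ has genus $1$, it has $2$-rank zero and is the first curve.
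If it has genus $2$, the map is purely inseparable, so $C$ is a Frobenius twist of a curve defined over $\F_2$ and is isomorphic to it.
Conversely, the function field of each reduction is finitely generated, so it already appears at some finite level.
\end{proof}

For $X_0(N2^n)$ we can be more precise.
For any $p\nmid N$, let $H\subset SL_2(\Z_p)$ be the group of matrices which are upper triangular modulo $p^n$.
Given a supersingular point $\mathsf A$ of $X_0(N)$ modulo $p$, the region of $X_0(Np^n)$ above its residue disk is
$$W_{\mathsf A}=\X_H/\Aut(\mathsf A),\qquad \Aut(\mathsf A)\subset D^1.$$

\begin{claim}\label{Claim:Count}
Let $p=2$.
Every component of positive genus in $W_{\mathsf A}$ is $y^2+y=x^3$ or $y^2+y=x^5$.
In $\X_H$ the second curve occurs $6(2n-9)$ times if $n\geq5$, and never if $n\leq4$.
\end{claim}
\begin{proof}
Since $-1\in H$, Claim \ref{Claim:Unequal} rules out $y^2+y=x^5+x^3$.
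Take $E=\Q_2(\sqrt2)$, and let $S'$ and $S''$ be the sets of $G$-conjugates of the points over $\zeta'$ and $\zeta''$ in all components of $\M$.
Then $S''$ is the set of points with reduction $y^2+y=x^5$.
At the points over $\zeta'$ and $\zeta''$, the group $E^1\times E^1$ acts on $H^1$ through $(\eta,\eta)$.
So by Claim \ref{Claim:Select}, $\HH_{S'}\oplus\HH_{S''}$ is precisely the part of $\HH$ coming from twists of the $\pi$ with trivial central character and conductor $3$ or $5$.

By the main theorem of \cite{IT2}, the whole conductor $3$ part is supported on points with reduction $y^2+y=x^3$.
It therefore lies in $\HH_{S'}$.
The character $(1,(-1)^{v_E})$ of $E^\times\times E^\times$ occurs at most four times in $\HH_{S'}$, since that group has two orbits on the components of $\M$.
For a suitable $\pi$ of conductor $3$, the representations $\pi$ and $\pi\otimes\omega_E$ account for all four.
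Each conductor $5$ twist class also contains this character, and $\HH_{S'}$ is stable under twisting.
So $\HH_{S''}$ is exactly the conductor $5$ part.

There are four $\pi$ of conductor $5$ with trivial central character \cite{Tu1}.
Their quadratic twists are these and four of conductor $6$, and all have $\dim\pi'=6$.
By newform theory the invariants of $\Gamma_0(2^n)\subset GL_2(\Z_2)$ in $\HH_{S''}$ vanish for $n\leq4$.
For $n\geq5$ they have dimension $12\bigl(4(n-4)+4(n-5)\bigr)$.
At this level $\M/p^\Z$ consists of two copies of $\X_H$.
So the images of $S''$ in $\X_H$ have total genus $12(2n-9)$, and it remains to show that none has genus $1$.

A point over $\zeta''$ is fixed by the diagonal $E^\times$, so its image in $\Omega$ retracts to the midpoint of an edge of the Bruhat--Tits tree.
Thus $\HH_{S''}=\bigoplus_e\HH_e$, summed over edges.
Let $K_e$ be the stabilizer of $e$, and $\gP_e$ the radical of its Iwahori order.
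Each $\pi$ in $\HH_{S''}$ is compactly induced from a two-dimensional representation $\Xi_e$ of $K_e$, trivial on $\Gamma\cap\pm(1+\gP_e^4)$ \cite[\S15]{BH}.
By Mackey's formula, the rest of $\pi|_{K_e}$ is induced from subgroups whose determinants have even valuation.
So its constituents also occur in the unramified quadratic twist of $\pi$, which differs from $\pi$.
By (B), however, the $\pi'^\vee$-part of $\HH_e$ induces a multiple of $\pi$.
This part is therefore a multiple of $\Xi_e$, and $\Gamma\cap\pm(1+\gP_e^4)$ acts trivially on $\HH_e$.

The group $H$ fixes a segment with vertices $0,\dots,n$.
It lies in $\pm(1+\gP_e^4)$ for the $n-4$ edges between $2$ and $n-2$.
Since odd squares are $1$ modulo $8$, the same holds for the $n-5$ edges which leave the segment at $3,\dots,n-3$.
Summing newform dimensions over the four quadratic characters of $\Z_2^\times$ gives $\dim\pi^H=2(2n-9)$.
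So these $2n-9$ edges carry all the $H$-invariants.
Points of $S''$ over them have images of genus $2$, and the others have rational images.
\end{proof}

\begin{example}
The curve $X_0(3)$ has one supersingular point modulo $2$, with six automorphisms.
Since $y^2+y=x^5$ has no automorphism of order $3$, the six copies of it for $n=5$ fall into two free orbits.
So the stable reduction of $X_0(96)$ at $2$ has exactly two supersingular components of genus $2$.
\end{example}

\section{Stable Model of $X_0(Np^n)$ for Odd $p$}\label{Sec:Odd}

From now on $p$ is odd.
We first find the stabilizers along the path to a CM point, and measure the path with the period maps.
This gives the widths in every $\X_H$.
We then take the quotient for $\Gamma_0(p^n)$, and finally account for extra automorphisms.

\subsection{Paths to CM Points}

Take $E=\Q_p(\alpha)$ with $\alpha^2$ a unit or uniformizer of $\Z_p$, and let $e$ be the ramification index.
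Write $M_2(\Q_p)=E\oplus E\sigma$, where $\sigma$ is conjugation, and $\OO_D=\OO_E\oplus\OO_Ej$, where $j\alpha=-\alpha j$.
Extend $v_E$ to $D$.
The order $\gA=\OO_E\oplus\OO_E\sigma$ is hereditary, with radical $\gP$.
It corresponds to a point $o$ of the Bruhat--Tits tree $\T\subset\Omega$, which is a vertex if $e=1$ and a midpoint if $e=2$.
For $m\geq1$ put
\begin{align*}
\Gamma_m&=\{g_0+g_1\sigma\in\Gamma\ :\ v_E(g_0-1)\geq m,\ v_E(g_1)\geq m/2\},\\
\Delta_m&=\{d_0+d_1j\in D^1\ :\ v_E(d_0-1)\geq m,\ v_E(d_1j)\geq m/2\}.
\end{align*}
We have $[D^1:\Delta_1]=p+1$.
All successive indices equal $p$, except that when $e=1$ we have $[\Gamma_m:\Gamma_{m+1}]=p^3$ for even $m$ and $[\Delta_m:\Delta_{m+1}]=p^3$ for odd $m$.

A \emph{CM point} is a point of $\X$ above some $z\in E\setminus\Q_p\subset\Omega$.
For each $E$ these form one orbit under the stabilizer of $\X$.
So we may choose our identifications to make a given CM point $P$ equal to $(A,V)=(t_E,0)$, where $\mathrm N(t_E)=t$.
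For $\beta\geq1$ let $W(\beta)$ be the connected component of $v(b)\geq\beta$ containing $P$.
By Claim \ref{Claim:Axis} it has a single point $\xi(\beta)$ over $\zeta_\beta$.
Put $\xi_m=\xi(\beta_m)$, where
$$\beta_m=p^m\quad(e=1),\qquad\beta_{2k}=p^k,\ \ \beta_{2k+1}=p^k(p+1)/2\quad(e=2).$$
By Claims \ref{Claim:Axis} and \ref{Claim:Exhaust}, the essential points of $\X$ are the $\xi_m$ with $e=1$ or $m$ odd, as $P$ varies.

\begin{claim}\label{Claim:Path}
Every point of the segment $(\xi_{m-1},\xi_m]$ has stabilizer $\Gamma_m$ in $\Gamma$ and $\Delta_m$ in $D^1$.
Both period maps are injective on the segment.
If $e=2$, both images have length $1/4$.
If $e=1$, the image under $\pi_{GH}$ has length $1/(p+1)$ for odd $m$ and $p/(p+1)$ for even $m$, and for $\pi_{HT}$ these values are interchanged.
\end{claim}
\begin{proof}
Let $\beta_{m-1}<\beta\leq\beta_m$.
On $W(\beta)$, the section $A$ ranges over a disk about $t_E$.
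The stabilizer of this disk in $\OO_E^\times$ is some $U_E^i$.
Its intersection with $E^1$ is the common kernel of the characters with $c<\beta$.
Its group of norms is the stabilizer of the disk $v(a-t)\geq\beta$, namely $\{\lambda:p^{v_p(\lambda-1)}\geq\beta\}$.
These two conditions give $i=m$.
The translates of $P$ by $g_0+g_1\sigma$ and $d_0+d_1j$ are $(g_0t_E,g_1t_E)$ and $(d_0t_E,d_1jt_E)$.
So they lie in $W(\beta)$ exactly for the elements of $\Gamma_m$ and $\Delta_m$.

Let $\infty_1$ and $\infty_2$ be the points over $\infty$ on the curve of $E$, with $t_E$ vanishing at $\infty_1$.
In suitable coordinates,
$$\pi_{GH}=V(\infty_1)/A(\infty_2),\qquad\pi_{HT}=V(\infty_2)/A(\infty_2).$$
Evaluation at $\infty_1$ is the Lubin--Tate logarithm $\sum_{k\in\Z}\varpi^{-k}X^{q^k}$, where $\varpi$ is a uniformizer and $q=p^{2/e}$ \cite[\S II.2.1]{FS}.
Its zeros are $Et_E$.
Evaluation at $\infty_2$ is, up to a constant, its composite with $j^{-1}$, and has zeros $Ejt_E$.
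None of the latter lies in the disk $v(A-t_E)>v(t_E)$, so $|A(\infty_2)|$ is constant there.

The Newton polygon now shows that $v_p(\pi_{GH})$ at $\xi(\beta)$ is linear in $\beta$ between consecutive powers of $q$, and increases by $1/e$ from each to the next.
The same holds for $\pi_{HT}$, except that for $e=1$ the breaks are at the odd powers of $p$.
This gives the injectivity and the lengths.
It also shows that $W(\beta)$ is a connected component of the inverse image of a closed disk under either period map.
So a translate of $W(\beta)$ by $\Gamma$ or $D^1$ either equals $W(\beta)$ or is disjoint from it.
As $\xi(\beta)$ is its only boundary point, the stabilizers are as stated.
\end{proof}

\begin{claim}\label{Claim:BT}
The map $\pi_{HT}$ is bijective over $\T$, and sends $\xi_0$ to $o$.
Regarding $\T$ as a subset of $\X$, the map $\pi_{GH}$ sends each half-edge bijectively onto a segment of length $(p-1)/(2(p+1))$.
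\end{claim}
\begin{proof}
The set $W(1)$ is given by $v(f(1))\geq v(t_E)$ and $v(f(\alpha))\geq v(\alpha t_E)$.
So $\xi_0$ is fixed by the diagonal $E^\times$, and by all pairs of equal norm in $\gA^\times\times\OO_D^\times$.
Its image in $\Omega$ is thus fixed by the involutions $\alpha$ and $\sigma$, whose only common fixed point is $o$.
Since $D^1$ fixes $\xi_0$, there is no other point over $o$.
Each $\X_H$ is a tree, so $D^1$ also fixes the arcs joining such points.
This proves the first statement.

No two points of a half-edge are $\Gamma$-equivalent, so $\pi_{GH}$ is injective on it.
Take $e=1$ and $j^2=p$.
Scale the coordinate $w=\pi_{GH}$ so that $d_0+d_1j$ acts by $w\mapsto(d_0w+pd_1)/(\bar d_1w+\bar d_0)$.
Translates of $P$ by elements of $\Delta_1$ with $d_1$ a unit have $v(b)=p$ and $v_p(w)=1$.
Hence $\xi_1$ maps to the disk $v_p(w)\geq1$, and $\xi_0$ maps to $v_p(w)\geq p/(p+1)$.
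The image of a midpoint is fixed by all of $D^\times$, so it is the disk $v_p(w)\geq1/2$.
\end{proof}

It follows that $\pi_{HT}(\xi_m)$, for $m\geq1$, is a disk whose points in $E$ are given by
\begin{equation}\label{Eq:Disk}
v_E\bigl((z_1-z)/(z-\bar z)\bigr)\geq m/2.
\end{equation}
Both this set of points and the stabilizer in $D^1$ are constant along $(\xi_{m-1},\xi_m]$.
So two CM paths can separate only at one of the $\xi_m$.

Now let $H\subset\Gamma$ be any compact open subgroup.
Consider one of the above segments, with stabilizer $\Gamma'$, whose image under $\pi_{GH}$ has length $l$.
The local degree of $\X_H\to\PP^1$ along it is $[\Gamma':\Gamma'\cap H]$.
So its image in $\X_H$ has width
\begin{equation}\label{Eq:Width}
l/[\Gamma':\Gamma'\cap H].
\end{equation}

\begin{claim}\label{Claim:Action}
Let $\xi_m$ be essential, with $m\geq1$.
Then $\Gamma_m/\Gamma_{m+1}$ acts faithfully on its reduction.
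The quotient by an element with
\begin{equation}\label{Eq:Central}
v_E(g_0-1)=m,\qquad v_E(g_1)>m/2
\end{equation}
is rational, and the quotient by an element with $v_E(g_1)=m/2$ is $y^p-y=x^2$.
The same holds for $\Delta_m/\Delta_{m+1}$.
\end{claim}
\begin{proof}
The pro-$p$ group $\Gamma_m$ fixes the direction toward $\xi_0$, and the direction toward $P$ has stabilizer $\Gamma_{m+1}$.
On a curve of $p$-rank zero, an automorphism of order $p$ has only one fixed point.
So the kernel of the action is $\Gamma_{m+1}$.
The quotient by $\Gamma_m$ is rational by (A), which settles the case of index $p$.

When the index is $p^3$, the group is the Sylow $p$-subgroup of the automorphism group of $y^p-y=x^{p+1}$, a Heisenberg group.
The elements \eqref{Eq:Central} generate its center, with quotient the $x$-line.
For each nontrivial central character, $H^1$ contains the Heisenberg representation once, and a non-central element fixes a line in it.
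The quotient by that element is thus an Artin--Schreier cover of the affine line with Swan conductor $2$.
\end{proof}

\subsection{Stable Model}

Let $n\geq2$ and $p\nmid N$.
The ordinary locus of $X_0(Np^n)$ consists of $2n$ affinoids with good reduction, described by Igusa curves \cite[Ch.\ 13]{KM}, \cite{Co}.
We call their reductions $O_0$, $O_n$, and $O_r^\pm$ for $0<r<n$, where $p^r$ is the order of the multiplicative part of the level structure.
They are joined through the regions $W_{\mathsf A}$.
Part (1) below contains the graph found in \cite{H}.

\begin{theorem}\label{Thm:Odd}
Let $i=|\Aut(\mathsf A)|/2$, and suppose that $p\nmid i$, as is automatic for $p\geq5$.
Then $W_{\mathsf A}$ contributes exactly the following to a semi-stable model of $X_0(Np^n)$.

(1) A chain of components $Z_r$, for $r=1,\frac32,2,\dots,n-1$.
The curve $Z_r$ is $y^2=x^{(p+1)/i}+1$ for $r\in\Z$, and is rational otherwise.
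Its nodes have these widths.
$$\begin{array}{ll}
Z_r\text{ with }Z_{r+1/2}: & i(p-1)p^{1-n}/(2(p+1)),\\
Z_1\text{ with }O_0,\text{ and }Z_{n-1}\text{ with }O_n: & ip^{2-n}/(p+1),\\
Z_r\text{ with each of }O_r^\pm\ (r\in\Z): & 2ip^{2-n}/(p^2-1).
\end{array}$$

(2) A tree rooted at each $Z_r$, with layers $1\leq m\leq L_r$, where
$$L_r=\min(r,n-r)-1\ \ (r\in\Z),\qquad L_r=2\min(r,n-r)-2\ \ (r\notin\Z).$$
Each component in layer $m$ meets one in layer $m-1$, and all components in a layer have equally many successors.
Table \ref{Table:Trees} gives the components in layer $m$ and the width of the node joining each to layer $m-1$.
\end{theorem}

\begin{table}[ht]
\begin{center}\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|c|}\hline
$r$ & $m$ & Curve & Number & Width\\ \hline
$\in\Z$ & odd & $y^p-y=x^{p+1}$ & $(p+1)p^{2m-2}/i$ & $p^{\lfloor3m/2\rfloor+1-n}/(p+1)$\\ \hline
$\in\Z$ & even & $y^p-y=x^2$ & $(p+1)p^{2m-1}/i$ & $p^{\lfloor3m/2\rfloor+1-n}/(p+1)$\\ \hline
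$\notin\Z$ & odd & $y^p-y=x^2$ & $2(p+1)p^{m-1}/i$ & $p^{\lfloor3m/4\rfloor+1-n}/4$\\ \hline
$\notin\Z$ & even & $\PP^1$ & $2(p+1)p^{m-1}/i$ & $p^{\lfloor3m/4\rfloor+1-n}/4$\\ \hline
\end{tabular}
\end{center}\caption{Layer $m$ of the Tree Rooted at $Z_r$}\label{Table:Trees}
\end{table}

\begin{proof}
Return to the group $H$ of Section \ref{Sec:Two}, and suppose first that $i=1$.
Since $\X_H$ is a tree, we must find the convex hull of its ends and its points of positive genus.
Let $T\subset H$ be the diagonal subgroup.
Parameterize its apartment by $r\in\mathbb R$, so that $H$ is the pointwise stabilizer of $[0,n]$.

\emph{The ends.}
The ray $\T/SL_2(\Z_p)$ runs to the boundary of the Lubin--Tate disk, so the ends of $\X_H$ are those of $\T/H$.
This quotient is the segment $[0,n]$, with one ray at each endpoint and two at each interior integer, since $T$ acts on the directions there through squares.
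Each ordinary component must receive one of these $2n$ rays, and the ray leaving at $r$ leads to multiplicative part of order $p^r$.

The $k$-th edge of a ray is an $H$-orbit of size $p^k$ at an endpoint, and of size $(p-1)p^{k-1}/2$ otherwise.
For any edge of $\T$, the index in \eqref{Eq:Width} is $p^{n-1}$ times the size of its orbit.
Claim \ref{Claim:BT} and a geometric series now give the widths in (1).

\emph{The curves on $\T$.}
Midpoints have rational reduction.
At a vertex, the coordinates $f(1)$ and $f(\alpha)$ turn the curve of Claim \ref{Claim:Axis} into $XY^p-X^pY=1$.
Here $SL_2(\F_p)$ acts linearly, and $D^1$ acts through the scalars $\mu_{p+1}$.
At a vertex other than $1,\dots,n-1$, the stabilizer in $H$ induces a nontrivial unipotent element of $SL_2(\F_p)$; off the apartment this comes from $T$.
The quotient is then rational.
At the vertices $1,\dots,n-1$, the group $H$ acts through the diagonal torus.
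The invariants $x=XY$ and $y=2XY^p-1$ satisfy $y^2=4x^{p+1}+1$.

\emph{The remaining points of positive genus.}
Let $\xi_m$ be essential, with $m\geq1$.
Write $h=\mathrm{diag}(1,-1)$ as $h_0+h_1\sigma$.
Then $h_0=\pm(z+\bar z)/(z-\bar z)$, and $v_E(h_1)\geq\min(0,v_E(h_0))$ because $\det h=-1$.

Suppose that $v_E(h_0)<m/2$.
Choose $\tau\in\Q_p$ with $v_E(\tau)=m-v_E(h_0)$.
This is possible when $e=2$ because both terms are odd.
Then $\cosh\tau+h\sinh\tau$ lies in $T$ and satisfies \eqref{Eq:Central}, so the image of $\xi_m$ is rational.

If instead $v_E(h_0)\geq m/2$, then the disk \eqref{Eq:Disk} contains $(z-\bar z)/2$.
So we may take $P$ to be \emph{special}, meaning that $z+\bar z=0$.
In this case $o$ is a point $r$ of the apartment.
If $m\geq e\min(r,n-r)$, then $H$ contains a unipotent $1+\nu$ with $\nu\in\gP^m\setminus\gP^{m+1}$.
It satisfies \eqref{Eq:Central} because $\det\nu=0$, so again the image is rational.

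There remain the special $P$ and the $m\leq L_r$.
For these, the triangular unipotent subgroups of $H$ lie in $1+\gP^{m+1}$, and hence in $\Gamma_{m+1}$.
So only $T$ matters, and
$$T\cap\Gamma_m=\exp(p^\kappa\Z_ph),\qquad\kappa=\lceil m/(2e)\rceil.$$
By Claim \ref{Claim:Action}, this group acts trivially on the reduction for odd $m$, and gives $y^p-y=x^2$ for $e=1$ and even $m$.
This proves the third column of the table, and shows that the trees are the images of the special paths up to $\xi_{L_r}$.

\emph{The numbers.}
Fix $r$ and $E$.
The special values of $z$ form one orbit under $\Z_p^\times$.
So the special points are permuted transitively by a subgroup of $G$ normalizing $H$, and the branching is uniform.
By \eqref{Eq:Disk} these $z$ lie in $(p-1)p^{\kappa-1}$ disks.
The group $T$ has two orbits on the disks, with stabilizer $\pm(T\cap\Gamma_m)$.
Over each disk lies a copy of $D^1/\Delta_m$, on which $T\cap\Gamma_m$ acts trivially and $-1$ acts as $-1\in D^1$.
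Hence, as a $D^1$-set,
\begin{equation}\label{Eq:Layer}
\text{the part of layer $m$ belonging to $E$ is two copies of }D^1/{\pm\Delta_m}.
\end{equation}
There is one field $E$ for $r\in\Z$ and there are two otherwise.
This gives the fourth column.

\emph{The widths.}
We have
$$[\Gamma_m:\Gamma_m\cap H]=p^{\kappa-1}[\Gamma_1:\Gamma_1\cap H]/[\Gamma_1:\Gamma_m].$$
For $e=1$ the two indices on the right are $p^{n-2}$ and $p^{m+2\kappa-3}$.
For $e=2$ they are $p^{n-1}$ and $p^{m-1}$.
Claim \ref{Claim:Path} and \eqref{Eq:Width} give the last column.

\emph{Automorphisms.}
For general $i$ prime to $p$, the group $\Aut(\mathsf A)$ is conjugate to $\mu_{2i}\subset\mu_{p+1}$.
It fixes $\T$ pointwise, so the widths in (1) are multiplied by $i$.
It acts on $Z_r$, for $r\in\Z$, by $(x,y)\mapsto(\lambda^2x,y)$ with $\lambda\in\mu_{2i}$.
By \eqref{Eq:Layer}, its quotient by $\pm1$ permutes every layer freely.
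\end{proof}

\subsection{Wild Automorphisms and Examples}

The only case left is $p=3$ with $i=3$ or $6$, which includes $X_0(3^n)$.

\begin{claim}\label{Claim:Three}
If $p=3$ divides $i$, then $W_{\mathsf A}$ is described by Theorem \ref{Thm:Odd} with $i/3$ in place of $i$, after the following changes to whichever layers are present.
\begin{itemize}
\item The widths in (1), and those between layers $0$ and $1$, are tripled.
\item For $r\in\Z$, each curve in layer $1$ becomes $y^3-y=x^2$ and has $9$ successors.
\item For $r\notin\Z$, three quarters of the curves in layer $1$ become rational and have one successor. The others keep their three successors, but the widths of the nodes to these are tripled, and each of these has only one successor.
\end{itemize}
\end{claim}
\begin{proof}
Let $\gamma=(-1+\sqrt{-3})/2\in\Aut(\mathsf A)$.
It lies in every $\Delta_1$, so it fixes $\T$ and the segments up to layer $1$, and it acts trivially on $Z_r$ for $r\in\Z$.
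Write $\sqrt{-3}=d_0+d_1j$.
If $e=1$ then $v_E(d_1j)=1/2$.
If $e=2$ and $v_E(d_0)=1$, then $\gamma\notin\Delta_2$.
If $e=2$ and $v_E(d_0)>1$, then $\gamma\in\Delta_2\setminus\Delta_3$.

The last case occurs when $\alpha$ and $\sqrt{-3}$ are orthogonal for the norm form on $\mathfrak p_D/\mathfrak p_D^2\cong\F_9$, where $\mathfrak p_D$ is the maximal ideal of $\OO_D$.
Conjugation by $\OO_D^\times$ divides the four lines of this plane into two orbits of size two, one for each ramified $E$.
So this case accounts for a quarter of layer $1$.
The quotient by $\gamma$ is now given by \eqref{Eq:Layer} and Claim \ref{Claim:Action}.
If $i=6$, the remaining involution acts freely on layer $1$ as before.
\end{proof}

When the genus is at least $2$, the stable model is obtained by repeatedly contracting rational components which meet the rest in at most two points, adding widths along any chain so contracted.

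\begin{example}
For $X_0(125)$ we have $i=3$ and $L_{3/2}=1$.
The theorem gives four curves of genus $2$ meeting a rational curve in nodes of width $1/100$, as in \cite{M1}.

For $X_0(5^5)$, each of $Z_2$ and $Z_3$ carries two curves of genus $10$.
Each of $Z_{3/2}$, $Z_{5/2}$ and $Z_{7/2}$ carries four of genus $2$.
The tree at $Z_{5/2}$ continues with $20$ rational curves and then $100$ curves of genus $2$, and its three widths are $1/2500$, $1/500$ and $1/100$.
With four Igusa curves of genus $6$, the total is $40+24+200+24=288$, the genus of $X_0(5^5)$.

Claim \ref{Claim:Three} gives $4$ elliptic components for $X_0(81)$ and $19$ for $X_0(243)$.
These also equal the genera.
\end{example}

\begin{remark}
For $p=2$, each $W_{\mathsf A}$ is a tree by (B), and its curves are given by Claim \ref{Claim:Count}.
An analogue of Table \ref{Table:Trees} would require the stabilizers in $SL_2(\Q_2)$ along the paths to the points of Section \ref{Sec:Two}.
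We have not computed these, so the branching and widths for $X_0(2^n)$ remain open.
\end{remark}

\end{document}
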